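\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Zp}{\mathbb Z/p\mathbb Z}
\newcommand{\Fb}{\overline F}
\newcommand{\cL}{\mathcal L}
\newcommand{\Tr}{\operatorname{Tr}}

\title{On the $3k-4$ conjecture and large $m$-sum-free sets in $\Zp$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P70, 11B13, 14N05}

\begin{document}

\begin{abstract}
The $3k-4$ conjecture predicts that a set $A\subseteq\Zp$ with $|2A|=2|A|+r\le\min\{3|A|-4,\,p-r-4\}$ lies in an arithmetic progression with at most $|A|+r+1$ terms. Candela, Gonz\'alez-S\'anchez and Grynkiewicz proved this when $|2A|\le 3p/4$ and $r\le 0.1368|A|-3$. Under the same density condition we allow $r\le 0.4|A|-3$. We also prove the conjecture for all values of $r$ when $|A|\le p/18$, which was known for $|A|<p/10^{215}$. The proofs replace exponential sums by the geometry of subspaces of a field extension of degree $p$. As applications, we lower the upper bound for the asymptotic density of $m$-sum-free sets from $1/3.1955$ to $1/3.4$, and we describe the sum-free sets of size at least $(p+3)/3.4$.
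\end{abstract}

\maketitle

\section{Introduction}

For a subset $A$ of an abelian group we write $2A=A+A$, and $m\cdot A=\{ma:a\in A\}$ for a dilate of $A$. Throughout, $p$ is a prime.

Finite sets of integers with $|2A|\le 3|A|-4$ are described by Freiman's $3k-4$ Theorem. We shall use it in the following form for two summands, which includes contributions of Lev and Smeliansky, of Stanchescu, and of Bardaji and Grynkiewicz (see \cite[Theorem 7.1]{Gr}).

\begin{theorem}\label{thm:Z}
Let $A,B\subseteq\Z$ be finite and nonempty, with $|A+B|\le|A|+|B|+r$ and $r\le\min\{|A|,|B|\}-4$. Then there are arithmetic progressions $P_A\supseteq A$, $P_B\supseteq B$ and $P_{A+B}\subseteq A+B$, all of difference $\gcd(A-A+B-B)$, with $|P_A|\le|A|+r+1$, $|P_B|\le|B|+r+1$ and $|P_{A+B}|\ge|A|+|B|-1$.
\end{theorem}

In $\Zp$, the Cauchy--Davenport Theorem gives $|A+B|\ge|A|+|B|-1$ for nonempty sets with $A+B\ne\Zp$. The expected analogue of Freiman's theorem is the following (see \cite[Conjecture 19.2]{Gr} and \cite{CGG}).

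\begin{conjecture}\label{conj}
Suppose that $A\subseteq\Zp$ is nonempty, $2A\neq\Zp$, and $|2A|=2|A|+r\le\min\{3|A|-4,\,p-r-4\}$. Then $A$ is contained in an arithmetic progression with at most $|A|+r+1$ terms, and $2A$ contains a progression of the same difference with at least $2|A|-1$ terms.
\end{conjecture}

The known cases trade the doubling constant against the density. Freiman \cite{Fr} treated $|2A|\le2.4|A|-3$ for $|A|<p/35$, and R{\o}dseth \cite{Ro} extended this to $|A|<p/10.7$. For sparser sets, the constant $2.4$ was raised to $2.48$ by Candela, Serra and Spiegel \cite{CSS}, to $2.59$ by Lev and Shkredov \cite{LSh} (for $100<|A|<0.0045p$), and to $2.7652$ by Lev and Serra \cite{LSe} (for $10\le|A|<1.25\cdot10^{-6}p$). Green and Ruzsa \cite{GR} reached the constant $3$ for $|A|<p/10^{215}$.

At high density, Candela, Gonz\'alez-S\'anchez and Grynkiewicz \cite{CGG} proved the conjecture when $|2A|\le\frac34p$ and $|2A|\le(2+\alpha)|A|-3$, where $\alpha\approx0.1368$. With no additional density restriction, Serra and Z\'emor \cite{SZ} obtained the constant $2.0001$, and Grynkiewicz \cite{Gr25} obtained $2.01$. The paper \cite{Gr25} also gives the constant $2.0527$ for $|2A|\le p-9(r+3)$, and a version of the Lev--Shkredov theorem in which the constant varies with the density.

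Our first result shows that Freiman's constant $2.4$ is valid in the whole density range of \cite{CGG}.

\begin{theorem}\label{thm:main1}
Let $A\subseteq\Zp$ be nonempty, with $|2A|=2|A|+r$. If
\[
|2A|\le 2.4|A|-3\qquad\text{and}\qquad|2A|\le\tfrac34p,
\]
then the conclusion of Conjecture \ref{conj} holds.
\end{theorem}

This contains the theorems of Freiman and R{\o}dseth, and both Theorems 1.3 and 1.4 of \cite{CGG}. Our second result reaches the optimal doubling constant.

\begin{theorem}\label{thm:main2}
Let $A\subseteq\Zp$ be nonempty, with $2A\ne\Zp$ and $|2A|=2|A|+r$. If
\[
|2A|\le3|A|-4\qquad\text{and}\qquad p\ge7|A|+11r+6,
\]
then the conclusion of Conjecture \ref{conj} holds. In particular, the conjecture is true whenever $|A|\le p/18$.
\end{theorem}

This contains the results on $2A$ quoted above from \cite{CSS,GR,LSe,LSh}. We do not prove the full conjecture. Our theorems say nothing when $|2A|>\frac34p$, or when both $|2A|>2.4|A|-3$ and $p<7|A|+11r+6$.

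Theorem \ref{thm:main1} also improves two applications given in \cite{CGG}. A set is \emph{$m$-sum-free} if it contains no solution of $x+y=mz$. For $m\ge3$, the largest density of such a set in $\Zp$ tends to a limit $d_m$ as $p\to\infty$ (see \cite{CS}), and it was shown in \cite{CGG} that $d_m\le1/3.1955$.

\begin{theorem}\label{thm:dm}
For every $m\ge3$ we have $d_m\le 1/3.4$.
\end{theorem}

The case $m=1$ is that of sum-free sets. For large $p$, the conclusion of the next theorem was obtained by Deshouillers and Lev \cite{DL} above density $0.318$, and in \cite{CGG} above density $0.313$. Note that $1/3.4<0.2942$.

\begin{theorem}\label{thm:sf}
If $A\subseteq\Zp$ is sum-free and $|A|\ge(p+3)/3.4$, then some nonzero dilate of $A$ is contained in $[\,|A|,p-|A|\,]$.
\end{theorem}

Our method is to view $A$ as a subspace of a field extension of degree $p$. Linear analogues of addition theorems go back to Hou, Leung and Xiang \cite{HLX}. The closest earlier work is the $3k-4$ Theorem for function fields, conjectured by Bachoc, Couvreur and Z\'emor \cite{BCZ} and proved by Couvreur and Z\'emor \cite{CZ}. Those papers also use sets of valuations, and \cite{CZ} uses Clifford's Theorem and the generic fibre of a pencil. There the function field is given, whereas here it has to be constructed. Geometrically, we study $p$ points which impose few conditions on quadrics. A conjecture of Eisenbud and Harris predicts that such points lie on a curve of small degree (see \cite{Ha,Pe}), and Theorem \ref{thm:curve} below is a statement of that kind.

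Theorems \ref{thm:main1} and \ref{thm:main2} are proved in Section \ref{sec:main}, and the applications are deduced in Section \ref{sec:app}.

\section{New ranges for the $3k-4$ conjecture in $\Zp$}\label{sec:main}

For a nonempty set $A\subseteq\Zp$ with $2A\ne\Zp$, we write
\[
k=|A|,\qquad|2A|=2k+r,\qquad C=(\Zp)\setminus2A,\qquad w=|C|.
\]
Thus $r\ge-1$ and $p-k=w+k+r$. A \emph{small lift} of $A$ is a set $\tilde A$ of $k$ integers, with $|2\tilde A|\le3k-4$, whose reduction mod $p$ is a nonzero dilate of $A$. The next lemma shows that it is enough to find a small lift. As in \cite{CGG}, it rests on Vosper's observation that $C-A$ is disjoint from $A$.

\begin{lemma}\label{lem:lift}
If $A$ has a small lift and $w\ge r+4$, then the conclusion of Conjecture \ref{conj} holds.
\end{lemma}

\begin{proof}
We have $r\le k-4$, since $|2A|\le|2\tilde A|$. Apply Theorem \ref{thm:Z} to $2\tilde A$. After a dilation, $A$ lies in an interval of $2k-3$ elements, and $C$ lies in an interval of $p-2k+1$ elements. Hence $A$ has two consecutive elements, and $C-A$ may be computed in $\Z$. As $|C-A|\le p-k=w+k+r$, Theorem \ref{thm:Z} places $A$ and $C$ in intervals of $k+r+1$ and $w+r+1$ elements. The complement of the second interval has $2k-1$ elements and lies in $2A$.
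\end{proof}

\subsection{Subspaces of a field extension of degree $p$}

Let
\[
F=\bigcup_{p\nmid n}\mathbb C((z^{1/n})),\qquad L=F(t),\qquad t^p=z,
\]
and let $\nu$ be the valuation with $\nu(z)=1$. By Puiseux's Theorem, every finite extension of $F$ has degree a power of $p$. In particular, \emph{every polynomial over $F$ of degree less than $p$ splits over $F$}. The $p$ embeddings of $L$ in the algebraic closure $\Fb$ identify $L\otimes\Fb$ with $\Fb^{\,p}$. An element of $L\setminus F$ has $p$ distinct nonzero coordinates.

Subspaces of $L$ are $F$-subspaces. We write $UV$ for the span of the products $uv$, and $U^j$ for the powers of $U$. For a triple $f=(f_0,f_1,f_2)\in U^{\oplus3}$ we put $fV=f_0V+f_1V+f_2V$. Varieties are taken over $\Fb$, and we keep the same letter for a vector space after extending scalars. A \emph{general} point is one outside a suitable proper closed subset. Since $F$ is infinite, a general point of an $F$-vector space, or of a vector bundle defined over $F$ on an open subset of it, can be chosen over $F$.

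The nonzero terms of an element $y=\sum_{a=0}^{p-1}c_at^a\in L^\times$ have distinct valuations. Let $v(y)\in\Zp$ be the index of the term of least valuation. Then $v(y)\equiv p\nu(y)\pmod p$, so $v(yy')=v(y)+v(y')$. For a subspace $K$ we write $v(K)=v(K\setminus\{0\})$.

\begin{lemma}\label{lem:basic}
Let $K\subseteq L$ be a subspace of dimension $n\ge1$.
\begin{enumerate}[\rm(i)]
\item We have $|v(K)|=n$ and $|2v(K)|\le\dim K^2$.
\item A nonzero vector of $K\otimes\Fb$ has fewer than $n$ zero coordinates.
\item If $2n-1\le p$, then $\dim(f_0K+f_1K)=2n-1$ for general $f_0,f_1\in K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Elements with distinct values of $v$ are linearly independent. If $a\in v(K)$, the elements of $K$ with $c_a=0$ form a hyperplane on which $v$ omits $a$. So $|v(K)|=n$ by induction, and (i) follows because $2v(K)\subseteq v(K^2)$.

Hence $K$ has a basis $t^a(1+\epsilon_a)$, $a\in v(K)$, with $\nu(\epsilon_a)>0$. Divide the coordinates of each basis vector by $t^a$ and pass to the residue field. We obtain the matrix $(\zeta^{aj})$, where $\zeta=e^{2\pi i/p}$. By Chebotarev's Theorem all its square minors are nonzero (see \cite{Tao}, where this is used to prove the Cauchy--Davenport Theorem). This gives (ii).

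For (iii), it suffices to find one pair over $\Fb$ such that all solutions of $f_0u_1=f_1u_0$ in $K$ are multiples of $(u_0,u_1)=(f_0,f_1)$. Take $f_0\neq0$ with $n-1$ zero coordinates and $f_1$ with none. Then $u_0$ vanishes where $f_0$ does, so $u_0=cf_0$ by (ii). Now $u_1-cf_1$ has at least $p-n+1\ge n$ zero coordinates, so it is zero.
\end{proof}

A \emph{character} of a subspace $U$ is a nonzero linear map $\chi:U\to F$ such that $uu'\mapsto\chi(u)\chi(u')$ extends to a linear form on $U^2$. We denote this form by $\chi^2$. Representing $A$ in $[0,p-1]$, let $U_A$ be the span of the $t^a$ with $a\in A$. Then $v(U_A)=A$ and $\dim U_A^2=|2A|$. The \emph{support} of a character $\chi$ of $U_A$ is $\{a\in A:\chi(t^a)\ne0\}$.

\begin{lemma}\label{lem:char}
If $|2A|\le3k-4$ and $U_A$ has a character with support $A$, then $A$ has a small lift.
\end{lemma}

\begin{proof}
Let $m$ be a common denominator, prime to $p$, of the numbers $\nu(\chi(t^a))$. The integers $\tilde a=m\big(a-p\,\nu(\chi(t^a))\big)$ reduce to $m\cdot A$. If $a_1+a_2=a_3+a_4+jp$, then $\chi(t^{a_1})\chi(t^{a_2})=z^j\chi(t^{a_3})\chi(t^{a_4})$, so $\tilde a_1+\tilde a_2=\tilde a_3+\tilde a_4$. Hence $|2\tilde A|\le|2A|$.
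\end{proof}

For a nonzero linear form $\varphi$ on $U^2$, let $K_\varphi=\{u\in U:\varphi(uU)=0\}$, and let $\rho(\varphi)\ge1$ be its codimension in $U$. The following dimension count is a form of Terracini's Lemma.

\begin{lemma}\label{lem:ter}
Let $U\subseteq L$ be a subspace of dimension $k\ge 1$.
\begin{enumerate}[\rm(i)]
\item Let $I$ be an irreducible variety of pairs $(e,\varphi)$ with $\varphi\neq0$ and $e\in K_\varphi^{\oplus3}$, and let $\Sigma$ be the closure of its image in $(U^2)^*$. At a general point of $I$,
\[
\dim U^2-\dim K_\varphi^2\ \ge\ \dim\Sigma\ \ge\ \dim I-3k+3\rho(\varphi).
\]
\item Suppose that $fU\ne U^2$ for general $f\in U^{\oplus3}$. Then a general triple over $F$ lies in a subspace $K\subset U$ of some codimension $\rho\ge1$ with $\dim K^2\le\dim U^2-3\rho-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The fibre of $I$ over $\varphi$ has dimension at most $3(k-\rho(\varphi))$, which gives the second inequality. Near a general point of $\Sigma$, the spaces $K_\varphi$ form a vector bundle. Differentiating $\varphi(uu')=0$ for local sections $u,u'$ of this bundle gives $\dot\varphi(uu')=-\varphi(\dot uu')-\varphi(u\dot u')=0$. Thus the tangent space of $\Sigma$ annihilates $K_\varphi^2$, which proves (i). For (ii), apply (i) to the pairs $(f,\varphi)$ with $f$ general, $\varphi\neq0$ and $\varphi(fU)=0$. They form an open subset of a vector bundle, of dimension at least $3k+1$.
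\end{proof}

\subsection{Sets with $|2A|\le\frac34p$}

We prove Theorem \ref{thm:main1} by induction, using the following dichotomy.

\begin{proposition}\label{prop:dich}
Suppose that $k\ge2r+4$ and $|2A|\le\frac34p$. Then either $U_A$ has a character with support $A$, or there is a nonempty set $A'\subset A$, with $\rho=|A\setminus A'|\ge1$, such that
\begin{equation}\label{eq:sub}
|2A'|\le|2A|-\max\{3,\,3\rho-1\}.
\end{equation}
\end{proposition}

The characters will come from eigenvectors of an operator attached to a general relation $f_0s_0+f_1s_1+f_2s_2=0$. This was suggested by the classical theory of focal points of families of linear spaces (see \cite{AG}).

\begin{proof}
Let $U=U_A$, and assume that there is no such set $A'$. By Lemma \ref{lem:basic}(i), every nonzero subspace $K\subset U$ of codimension $\rho\ge1$ satisfies
\begin{equation}\label{eq:stable}
\dim U^2-\dim K^2\le\max\{2,\,3\rho-2\}.
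\end{equation}
By Lemma \ref{lem:ter}(ii), it follows that $fU=U^2$ for general $f$.

Let $W$ be the orthogonal complement of $U^2$ for the trace form of $L/F$, so that $\dim W=w$. The space $fW$ is orthogonal to $U$. Since $3w\ge2k+r$ and $r<k$, we get $\dim fW\le w+k+r<3w$. Let $\Pi$ be the variety of all $(f,s,y)\in U^{\oplus3}\times U^{\oplus3}\times W^{\oplus3}$ with
\[
f_0s_0+f_1s_1+f_2s_2=0,\qquad f_0y_0+f_1y_1+f_2y_2=0,
\]
where $f$ lies in the open set on which $f_0$ is invertible, $fU=U^2$, and $\dim fW$ is maximal. It is a vector bundle over that set. For each $f$, the triples $s$ form a space of dimension $k-r$, and the triples $y$ form a nonzero space.

At a point of $\Pi$, let $\Phi$ be the space of linear forms on $U^2$ given by
\begin{equation}\label{eq:Phi}
x\mapsto\Tr\big(x\,(u_1y_1+u_2y_2)/f_0\big),\qquad u_1,u_2\in U.
\end{equation}
These forms vanish on $f_0U$, so they are determined by their values on $f_1U+f_2U$. Put $h_1=-s_2$ and $h_2=s_1$, so that
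\begin{equation}\label{eq:fh}
f_1h_2-f_2h_1=-f_0s_0.
\end{equation}

\medskip\noindent\textbf{Step A.} \emph{There is a linear map $T:\Phi\to\Phi$ with $(T\varphi)(f_iu)=\varphi(h_iu)$ for $i=1,2$ and all $u\in U$.}

Both $s$ and $y$ are orthogonal to $f$, so their cross product equals $\lambda f$, where $\lambda=(s_1y_2-s_2y_1)/f_0$. Each $\lambda f_i$ lies in $UW$, and so is orthogonal to $U$. Hence $\lambda$ is orthogonal to $fU=U^2$, that is, $\lambda\in W$. Therefore, everywhere on $\Pi$,
\[
f_1y_1+f_2y_2\in f_0W\qquad\text{and}\qquad h_1y_1+h_2y_2\in f_0W.
\]
Let $\varphi$ be the form \eqref{eq:Phi}. Choose a tangent vector to $\Pi$ with $\dot f=(0,u_1,u_2)$, and let $\varphi'\in\Phi$ be the form given by $\dot h_1,\dot h_2$ in place of $u_1,u_2$. Differentiating the two relations, we find that
\[
\varphi(x)=-\Tr\big(x(f_1\dot y_1+f_2\dot y_2)/f_0\big),\qquad
\varphi'(x)=-\Tr\big(x(h_1\dot y_1+h_2\dot y_2)/f_0\big)
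\]
for $x\in U^2$. By \eqref{eq:fh}, the difference $\varphi'(f_iu)-\varphi(h_iu)$ equals $\pm\Tr(us_0\dot y_{3-i})=0$. This property determines $\varphi'$ in $\Phi$, and we set $T\varphi=\varphi'$.

\medskip\noindent\textbf{Step B.} \emph{At a general $F$-point of $\Pi$, the space $\Phi$ is spanned by forms $\chi^2$ with $\chi$ a character of $U$.}

Over the open subset of $\Pi$ where $\dim\Phi$ is maximal, the eigenvalues $\tau$ of $T$ define a finite cover. Fix an irreducible component of this cover, and put
\[
e=(f_0,\ h_1-\tau f_1,\ h_2-\tau f_2).
\]
Every eigenvector for $\tau$ vanishes on $eU$. Let $q\ge1$ be the general value of $\dim U^2-\dim eU$.

The triples $(f,s,\tau)$ that occur form a family of dimension at least $3k+(k-r)$. Given $e$, such a triple is determined by $(s_0,f_1,f_2,\tau)$, and \eqref{eq:fh} gives $s_0e_0-f_2e_1+f_1e_2=0$. The linear relations on $e$ with coefficients in $U$ form a space of dimension $k-r+q$. So a general $e$ arises from a family of dimension at most $k-r+q+1$, and the triples $e$ form a family of dimension at least $3k-q-1$. Hence the pairs $(e,\varphi)$, with $e$ general in this family, $\varphi\neq0$ and $\varphi(eU)=0$, form an irreducible variety $I$ with $\dim I\ge3k-1$.

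Since $\dim\Phi<p$, all eigenvalues at an $F$-point of $\Pi$ lie in $F$. Thus a general point $(e,\varphi)$ of $I$ can be chosen over $F$. The subspace $K=K_\varphi$ contains $f_0$, so it is nonzero. Lemma \ref{lem:ter}(i) gives $\dim U^2-\dim K^2\ge\dim\Sigma\ge3\rho(\varphi)-1$. Comparing with \eqref{eq:stable}, we obtain
\[
\rho(\varphi)=1,\qquad\dim U^2-\dim K^2=\dim\Sigma=2.
\]
In particular $\varphi$ is a multiple of $\chi^2$ for a character $\chi$. Moreover $I$ is dense in the irreducible variety $I'=\{(e',\varphi'):\varphi'\in\Sigma\setminus\{0\},\ e'\in K_{\varphi'}^{\oplus3}\}$, which has dimension $3k-1$.

A general triple $e'$ in $K$ satisfies $e'K=K^2$. Otherwise Lemma \ref{lem:ter}(ii), applied to $K$, would give a nonzero subspace of codimension $\rho+1$ in $U$ whose square has codimension at least $3\rho+3$ in $U^2$, contrary to \eqref{eq:stable}. Also $KU$ has codimension at most $1$ in $U^2$, so $e_0'U\not\subseteq K^2$ for general $e'_0\in K$. Thus $e'K+e_0'U$ has codimension $1$ in $U^2$. This is an open condition on $I'$, so it holds at a general point of $I$. In other words,
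\begin{equation}\label{eq:only}
\text{the only forms vanishing on $eK+f_0U$ are the multiples of $\varphi$.}
\end{equation}
So $\varphi$ spans the eigenspace of $\tau$. If $(T-\tau)\psi=\varphi$ with $\psi\in\Phi$, then $\psi(e_iu)=\varphi(f_iu)=0$ for $u\in K$ and $i=1,2$. By \eqref{eq:only}, $\psi$ would be a multiple of $\varphi$, which is absurd. This applies to every component of the cover. Hence $T$ is diagonalizable, and Step B follows.

\medskip\noindent\textbf{Step C.} \emph{Any two elements $a,b\in A$ lie in the support of a common character.}

Fix a nonzero $u\in U$. By Step B, it suffices to show that $\Tr(t^at^buy_1/f_0)$ is not identically zero on $\Pi$. Permuting indices if necessary, take an $F$-point with $y_1\ne0$ and $f_0/f_2\in L\setminus F$. For a scalar $c$, replace $f_0,s_2,y_2$ by $f_0+cf_2$, $s_2-cs_0$, $y_2-cy_0$. For all but finitely many $c$ this is again a point of $\Pi$. The trace becomes a rational function of $c$ with $p$ distinct poles, so it is not zero.

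\medskip\noindent\textbf{Step D.} \emph{Some character has support $A$.}

Suppose not, and fix $a\in A$. By Step C, there are supports $B_1,\dots,B_N\subsetneq A$, all containing $a$, whose union is $A$. By the definition of a character, $2B_i$ is disjoint from $A+(A\setminus B_i)$. Put $D_j=B_1\cup\dots\cup B_j$ and $E_j=2B_1\cup\dots\cup2B_j$.

We have $|E_j|\ge2|D_j|-1$. For $j=1$ this is the Cauchy--Davenport Theorem. If $j>1$ and $B=B_j\setminus D_{j-1}$ is nonempty, then $B_j+B$ is disjoint from $E_{j-1}$ and has at least $|B_j|+|B|-1\ge2|B|$ elements, which gives the inductive step.

If $D_j\ne A$, then $E_j$ is disjoint from $A+(A\setminus D_j)$, so $(2|D_j|-1)+(2k-|D_j|-1)\le2k+r$. That is, $|D_j|\le r+2$. In the same way $|B_i|\le r+2$ for each $i$. Thus $D_j\ne A$ implies $|D_{j+1}|\le2r+3<k$. By induction $D_N\ne A$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
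Put $\sigma=k-r$. The hypotheses give
\begin{equation}\label{eq:num}
2k\ge5r+15,\quad 2\sigma\ge3r+15,\quad w\ge2r+5,\quad p\ge8r+20,\quad p+\sigma\ge\tfrac13(11k+r).
\end{equation}
We argue by induction on $k$. By Lemma \ref{lem:lift}, it suffices to find a small lift of $A$. By Proposition \ref{prop:dich} and Lemma \ref{lem:char}, we may assume that there is a set $A'$ satisfying \eqref{eq:sub}. Write $k'=|A'|$ and $|2A'|=2k'+r'$. Then
\[
-1\le r'\le r-1\qquad\text{and}\qquad k'-r'\ge\sigma-1.
\]
Since $\max\{3,3\rho-1\}\ge2.4\rho$, the induction hypothesis applies to $A'$. After dilating and translating $A$, we have $\{0,n'\}\subseteq A'\subseteq[0,n']$ with $h'=n'+1-k'\le r'+1$, and $2A'$ contains an interval of $2k'-1$ elements. As $2n'+1<p$, we may compute $2A'$ in $\Z$.

\medskip\noindent\textbf{Step A.} \emph{After a translation, $A$ contains a set $B\subseteq[0,n]$, with $n\le n'$, such that $b=|B|$ and $h=n+1-b$ satisfy $h\le r$ and $b\ge\sigma-2+2h$.}

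Call the elements of $[0,n']\setminus A'$ holes. Let $[e,2n'-e']$ be a longest interval in $2A'$. Then $e+e'\le2h'\le n'$. Remove the two ends $[0,e)$ and $(n'-e',n']$ from $[0,n']$. Let $B$ be what remains of $A'$, and let $j$ be the number of holes removed.

Since $e-1$ and $2n'-e'+1$ are not in $2A'$, at most half of each end lies in $A'$. So $b\ge k'-j$. There are $2h'-r'-1$ elements $x\in[0,2n']\setminus2A'$. For each of them, either $x$ is a hole in the left end or $x-n'$ is a hole in the right end. So $j\ge2h'-r'-1$. As $h=h'-j$, we get $b-2h\ge k'-2h'+j\ge k'-r'-1\ge\sigma-2$.

\medskip\noindent\textbf{Step B.} \emph{Either $A$ lies in an interval of at most $\max\{k+2r+3,\ \frac23k+3r+5\}$ elements, or $A$ lies in two disjoint intervals with at most $3r+6$ elements in total.}

The set $C$ misses an interval of $2k'-1\ge n$ elements. So for some integer $x_0$ we can represent $C$ in $[x_0+n,x_0+p)$ and $A$ in $[x_0,x_0+p)$. The integer set $C-B$ lies in $[x_0,x_0+p)$ and is disjoint from $A$, whence
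\begin{equation}\label{eq:CB}
|C-B|\le w+k+r.
\end{equation}
The \emph{window} of $a\in A$ is $a+[0,n]$. It meets $C$ in the same points in $\Z$ as in $\Zp$, and there are at most $h$ of them, because $a+B\subseteq2A$. Call $a$ \emph{separating} if $C$ has a point less than $a$ and a point greater than $a+n$.

Suppose that $a$ is separating. The parts $C_1,C_2$ of $C$ on the two sides of its window give disjoint sets $C_i-B$, of sizes at least $|C_i|+b-1$. By \eqref{eq:CB} we get $2(b-1)-h\le k+r$, and so
\begin{equation}\label{eq:h}
3h\le3r+6-k.
\end{equation}
Next, no point of $C$ lies strictly between the windows of two separating elements. Otherwise the same count with three parts would give $k+r\ge3(b-1)-2h\ge3\sigma-9$, contrary to \eqref{eq:num}.

Call a point of $C$ \emph{free} if it lies in no window. A point of $C$ in the window of a separating element lies in the window of the first or of the last separating element. Among the windows with no point of $C$ to their left, the last one contains all the points of $C$ that the others contain. The same holds symmetrically on the right. Hence at least $w-4h$ points are free, and at least $w-2h$ if no element is separating. By \eqref{eq:num}, \eqref{eq:h} and $h\le r$, there is a free point in either case.

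A \emph{gap} is a maximal interval of $(\Zp)\setminus A$. A gap containing $m\ge1$ free points has at least $n+m$ elements, since its first $n$ elements lie in a window. Any element of $A$ between two free points is separating, and its window lies between them. So the free points occupy at most two gaps. Recall that $n=b+h-1$.

If they occupy two gaps, then these have at least $2n+w-4h\ge w+2\sigma-6$ elements in total. The two remaining intervals then have at most $3r+6$ elements. If they occupy one gap and no element is separating, then this gap has at least $n+w-2h\ge w+\sigma-3$ elements, so its complement has at most $k+2r+3$. If they occupy one gap and some element is separating, then this gap has at least $w+\sigma-3-h$ elements. By \eqref{eq:h}, its complement has at most $\frac23k+3r+5$. This proves Step B.

\medskip\noindent\textbf{Step C.} \emph{The set $A$ has a small lift.}

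If $A$ lies in an interval of $\ell$ elements, then its natural lift satisfies $|2\tilde A|\le|2A|+\max\{0,2\ell-1-p\}$. This lift is small provided that
\begin{equation}\label{eq:arc}
2\ell\le p+\sigma-3.
\end{equation}
For the two values of $\ell$ in Step B, the last inequality in \eqref{eq:num} reduces \eqref{eq:arc} to $11r+27\le5k$ and to $17r+39\le7k$ respectively. Both follow from $2k\ge5r+15$.

It remains to treat two intervals. After a translation they are
\[
I_1=[0,\ell_1),\qquad I_2=[\ell_1+\gamma_1,\ \ell_1+\gamma_1+\ell_2),
\]
where $\Lambda=\ell_1+\ell_2\le3r+6$, $p=\Lambda+\gamma_1+\gamma_2$ and $0\le\gamma_1\le\gamma_2$. We may assume that \eqref{eq:arc} fails for $\ell=\Lambda+\gamma_1$, so that $2\gamma_1\ge p+\sigma-2-2\Lambda$. Lift $2\cdot A$ by sending $a\in A\cap I_1$ to $2a$ and $a\in A\cap I_2$ to $2a-p$.

Each interval $I_i+I_j$ has fewer than $p$ elements, and an element of $2I_2$ congruent to an element of $2I_1$ exceeds it by exactly $p$. So each residue class contains at most one even and at most one odd element of $2\tilde A$. It contains both only if it comes from an overlap, mod $p$, of $I_1+I_2$ with $2I_1$ or $2I_2$. Comparing endpoints, and writing $x_+=\max\{x,0\}$, we obtain
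\[
|2\tilde A|-|2A|\le\sum_{i,j}(\ell_i-\gamma_j)_+\le\sum_j(\Lambda-\gamma_j)_+=\max\{0,\ \Lambda-\gamma_1,\ 3\Lambda-p\}.
\]
By \eqref{eq:num} we have $4\Lambda+10\le12r+34\le p+3\sigma$, so $\Lambda-\gamma_1\le2\Lambda+1-\frac12(p+\sigma)\le\sigma-4$. We also have $3\Lambda+4\le9r+22\le p+\sigma$. Hence $|2\tilde A|\le|2A|+\sigma-4=3k-4$, as required.
\end{proof}

\subsection{Sets with $|2A|\le3|A|-4$}

We say that a subspace $U\subseteq L$ \emph{lies on a curve} if there are a smooth projective geometrically connected curve $X$ over $F$, a closed point $P$ with residue field $L$, and a line bundle $\cL$ of degree less than $p/2$, trivialized at $P$, such that $U$ is contained in the image of the evaluation map $H^0(X,\cL)\to L$. Evaluation at $P$ is injective for every line bundle of degree less than $p$. So we may then regard $U$ and $U^2$ as spaces of sections of $\cL$ and $\cL^2$. We shall deduce Theorem \ref{thm:main2} from the following result.

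\begin{theorem}\label{thm:curve}
Let $U\subseteq L$ be a subspace with $\dim U=k$ and $\dim U^2=2k-1+g$. If $0\le g\le k-3$ and $p\ge7k+11g-5$, then $U$ lies on a curve.
\end{theorem}

The next lemma is Castelnuovo's classical argument; compare \cite{CZ}.

\begin{lemma}\label{lem:cast}
Suppose that $U$ lies on a curve, with $\dim U=k$, $\dim U^2=2k-1+g$ and $0\le g\le k-3$. Then we can choose $X$ of genus at most $g$ and $\cL$ of degree at most $k-1+g$. Moreover, given finitely many nonzero elements of $U$, some character of $U$ vanishes on none of them.
\end{lemma}

\begin{proof}
Replace $X$ by the normalization of its image in $\mathbb P(U^*)$, and $\cL$ by the hyperplane bundle, of degree $n$ say. The image of $P$ still has residue field $L$, since this field contains the ratios of elements of $U$. A general hyperplane section consists of $n$ points in linearly general position in $\mathbb P^{k-2}$, and these impose at least $\min\{n,2k-3\}$ conditions on quadrics \cite[Chapter III]{ACGH}. So $\dim U^2\ge k+\min\{n,2k-3\}$, which forces $n\le k-1+g<2k-2$. By Clifford's Theorem $\cL$ is nonspecial, so the genus is at most $n+1-k\le g$. Finally, the points of a general hyperplane section over $F$ have degree less than $p$, so they are $F$-rational. Evaluation at one of them is the required character.
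\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curve}]
We use induction on $k$. Lemma \ref{lem:basic}(iii) gives $\dim K^2\ge2\dim K-1$ for all nonzero $K\subseteq U$. So the induction hypothesis applies to every nonzero subspace $K\subset U$ of codimension $\rho\ge1$ with $\dim K^2\le\dim U^2-3\rho$. By Lemma \ref{lem:cast}, such a subspace lies on a curve of genus at most $g$, with $\deg\cL\le k-1+g$.

\medskip\noindent\textbf{Case 1:} \emph{$fU\ne U^2$ for general $f\in U^{\oplus3}$.}

By Lemma \ref{lem:ter}(ii) and induction, a general triple $f$ over $F$ is the value at $P$ of a triple $G=(G_0,G_1,G_2)$ of sections of such a bundle $\cL$ on such a curve $X$. We show that all of $U$ lies on this curve.

Over $\Fb$, consider the tuples consisting of a smooth connected projective curve of genus at most $g$, distinct points $x_1,\dots,x_p$ on it, a line bundle of degree between $0$ and $k-1+g$ trivialized at these points, and three sections whose values form an element of $U^{\oplus3}$. These tuples form a bounded family. So they are parametrized by finitely many smooth varieties, each mapping to $U^{\oplus3}$. By generic smoothness, these maps have surjective differential at every point above a general $f$. Hence, for each $u\in U$, the tuple given by $(X,P,\cL,G)$ has a first-order deformation with values $f+\epsilon(0,0,u)$.

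Trivialize the deformations of the curve and of the bundle locally, and write the deformed sections as $G+\epsilon\dot G$. Let $G'$ be the derivative of $G$ with respect to a local parameter. Another choice of trivializations changes $\dot G$ by a linear combination of $G$ and $G'$. So the determinants $\det(G,G',\dot G)$ define a global section of $\cL^3\otimes\omega_X$ over $\Fb$. At $x_j$, the vector $\dot G$ differs from the $j$-th coordinate of $(0,0,u)$ by a combination of $G$ and $G'$. So this section has value $uN(P)$ at $P$, where
\[
N=G_0G_1'-G_1G_0'\in H^0(X,\cL^2\otimes\omega_X).
\]
By linear algebra there is also a section over $F$ with this value. We have $N\ne0$, since $G_0/G_1$ is not constant. Also $\deg(\cL^3\otimes\omega_X)\le3k+5g-5<p/2$, and in particular $N(P)\ne0$. Rescaling the trivialization by $N(P)$, we see that $U$ lies on a curve.

\medskip
From now on, fix a general triple $f$ over $F$, and assume that $fU=U^2$. Consider the graded rings $S=\bigoplus_{j\ge0}U^j$ and $Q=S/(f_0,f_1)$. We have $Q_{j+1}=f_2Q_j$ for $j\ge1$, and $\dim Q_2=g$ by Lemma \ref{lem:basic}(iii).

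\medskip\noindent\textbf{Case 2:} \emph{$Q_4\ne0$.}

The space $V=Q_2/\{x:xQ_2=0\}$ is then nonzero. For $u\in U$, define an operator $T_u$ on $V$ by $T_u(f_2a)=ua$, where $a\in Q_1$. The identity $(ua)(f_2b)=(f_2a)(ub)$ shows that $T_u$ is well defined, and self-adjoint for the nondegenerate pairing $V\times V\to Q_4$. Hence
\[
\big(T_uT_{u'}(f_2a)\big)(f_2b)=uu'ab.
\]
It follows that the $T_u$ commute, and that $\sum T_{u_i}T_{u_i'}=0$ whenever $\sum u_iu_i'=0$. As $\dim V<p$, they have a common eigenvector over $F$. Its eigenvalues give a character $\chi$ of $U$ with $\chi(f_0)=\chi(f_1)=0$ and $\chi(f_2)=1$.

The characters of $U$ over $\Fb$, up to scalars, form a projective variety. The general pair $f_0,f_1$ has no common zero on its components of dimension at most $1$. So $\chi$ lies on a component of dimension at least $2$, and the affine cone has a tangent space of dimension at least $3$ at $\chi$. Each tangent vector $\dot\chi$ gives a linear form $uu'\mapsto\chi(u)\dot\chi(u')+\dot\chi(u)\chi(u')$ on $U^2$. This form determines $\dot\chi$, and it vanishes on $K^2$, where $K=\ker\chi$. Thus $\dim K^2\le\dim U^2-3$, and $K$ lies on a curve by induction.

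Take $u\in U\setminus K$. Both $K^2$ and $uK$ lie in the kernel of $\chi^2$, which has dimension at most $3k-5$. Their dimensions add up to at least $(2k-3)+(k-1)$. So $\kappa u\in K^2$ for some nonzero $\kappa\in K$. Then $\kappa U\subseteq K^2\subseteq H^0(X,\cL^2)$, and $\deg\cL^2\le2(k-1+g)<p/2$. Hence $U$ lies on a curve.

\medskip\noindent\textbf{Case 3:} \emph{$Q_4=0$.}

Put $n_j=\dim U^j$. Since $f_0U^j\cap f_1U^j$ contains $f_0f_1U^{j-1}$, we have
\[
n_{j+1}-n_j\le n_j-n_{j-1}+\dim Q_{j+1}.
\]
Here $\dim Q_3\le g$, and $Q_j=0$ for $j\ge4$. So $n_{j+1}-n_j\le k-1+2g$ for $j\ge2$, and
\begin{equation}\label{eq:n7}
n_7\le2k-1+g+5(k-1+2g)=7k+11g-6<p.
\end{equation}
Let $x$ be an indeterminate, and let $R=S[x]/(f_0-xf_1)$, graded by the degree in $S$. Then $R_{j+1}=f_1R_j$ for $j\ge3$. For $c\in\Fb$, the vector $f_0-cf_1$ has at most one zero coordinate. By \eqref{eq:n7} and Lemma \ref{lem:basic}(ii), multiplication by it is injective on $U^7\otimes\Fb$. Therefore $R_8$ is a torsion-free $F[x]$-module. Hence so are the modules
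\[
M_j=R_j/\{y:yR_{8-j}=0\},\qquad j=3,4,5.
\]
Multiplication by $u\in U$ gives maps $M_3\to M_4\to M_5$. For $u=f_1$ these maps are surjective. They are also injective, because $R_{8-j}=f_1R_{7-j}$ for $j=3,4$. So we can define operators $T_u=f_1^{-1}u$ on $M_3$. They commute, since $f_1^2T_uT_{u'}=uu'$ as maps $M_3\to M_5$. Moreover $T_{f_0}=x$. They therefore generate a commutative algebra $\mathcal A$ which is finite and torsion-free over $F[x]$.

The ring homomorphism $R\to L$ given by $x\mapsto f_0/f_1$ induces nonzero maps $M_j\to L$, under which $T_u$ becomes multiplication by $u/f_1$. So there is a homomorphism $\mathcal A\to L$ with $T_u\mapsto u/f_1$. Choose a minimal prime $\mathfrak p$ of $\mathcal A$ inside its kernel, and let $X$ be the smooth projective curve whose function field is the fraction field $E$ of $\mathcal A/\mathfrak p$. The field $E$ is a residue field of $\mathcal A\otimes F(x)$, which acts faithfully on $M_3\otimes F(x)$. Hence
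\[
[E:F(x)]\le\operatorname{rank}M_3\le n_3-n_2\le k-1+2g<p/2.
\]
Neither $F$ nor $L$ has a proper extension of degree less than $p$. So $X$ is geometrically connected, and a point $P$ of $X$ above the kernel of $\mathcal A\to L$ has residue field $L=F(f_0/f_1)$.

Since $uU^3\subseteq f_0U^3+f_1U^3$, the operator $T_u$ acts on the generators $U^3$ of $M_3$ by a matrix whose entries have degree at most $1$ in $x$. Thus $T_u$ is integral over $F[x]$, and $T_u/x$ is integral over $F[1/x]$. So $T_u$ defines a section of $x^*\mathcal O(1)$ on $X$, with value $u/f_1$ at $P$. This bundle has degree $[E:F(x)]<p/2$, so $U$ lies on a curve.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Apply Theorem \ref{thm:curve} to $U_A$, with $g=r+1$. By Lemma \ref{lem:cast}, $U_A$ has a character with support $A$. As $w\ge5k+10r+6\ge r+4$, Lemmas \ref{lem:char} and \ref{lem:lift} give the conclusion. For the last statement, note that $7k+11r+6<18k$ when $r\le k-4$.
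\end{proof}

\section{Consequences for $m$-sum-free sets in $\Zp$}\label{sec:app}

We follow the scheme of \cite{CR,CGG}. Let $A$ be $m$-sum-free, where $p\nmid m$, and suppose that $k=|A|\ge(p+3)/3.4$. Since $2A$ and $m\cdot A$ are disjoint,
\[
|2A|\le p-k\le\min\{2.4k-3,\ \tfrac34p\}.
\]
So Theorem \ref{thm:main1} applies, and we may dilate $A$ so that its progressions have difference $1$. As $k+r+1\le p-2k+1$, we conclude that
\begin{equation}\label{eq:two}
\text{each of $A$ and $m\cdot A$ lies in an interval of $\ell=p-2k+1$ elements.}
\end{equation}
Here $\ell<\frac7{17}p$ and $\ell<1.4k$.

\subsection{An upper bound for $d_m$}

\begin{proof}[Proof of Theorem \ref{thm:dm}]
Fix $m\ge3$, and let $I,J\subset\mathbb R/\Z$ be arcs of length $\theta=7/17$. Write $m\theta=j+\eta$ with $j\in\Z$ and $0\le\eta<1$. The set of $x\in I$ with $mx\in J$ is a union of $O(m)$ arcs, of total length at most
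\[
\frac{j\theta+\min\{\eta,\theta\}}{m}\le\theta^2+\frac{\theta(1-\theta)}{m}<0.26.
\]
So \eqref{eq:two} gives $k\le0.26p+O(m)$. For large $p$ this contradicts $k\ge(p+3)/3.4$.
\end{proof}

\subsection{Large sum-free sets}

\begin{proof}[Proof of Theorem \ref{thm:sf}]
By \eqref{eq:two}, we may regard $A$ as a set of integers in an interval of $\ell<1.4k$ elements. Suppose that some $\delta\in[1,k-1]$ is not in $A-A$. Then $A$ and $A+\delta$ are disjoint, so $\delta\ge2k-\ell>0.6k$ and $\ell<3\delta$. A residue class mod $\delta$ therefore meets the interval in at most three points. It contains at most two elements of $A$ if it meets the interval in three points, and at most one otherwise. Hence
\[
k\le\delta+\max\{0,\ell-2\delta\}=\max\{\delta,\ell-\delta\}<k,
\]
which is absurd. So $A-A$ contains $[-(k-1),k-1]$. A sum-free set is disjoint from its difference set, and therefore $A\subseteq[k,p-k]$.
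\end{proof}

\end{document}
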